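\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\PVI}{{\rm P}_{\rm VI}}

\begin{document}

\title{Algebraic Independence and the Sixth Painlev\'e Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two solutions of Painlev\'e VI may be tied together by a B\"acklund transformation or, for special parameters, by a quadratic transformation. For generic parameters it is known that no further algebraic relations occur. We treat all values of the parameters. The equations may differ from one another, and their independent variables may be algebraic functions of one another. Outside the family of Picard, every algebraic dependence among non-classical solutions and their derivatives is shown to come from a pair of solutions related by these two kinds of transformation. In particular they generate all algebraic transformations of the equation, and each solution depends algebraically on exactly one, two or four solutions of its own equation. The proof compares the local data of the solutions at the fixed singularities $t=0,1,\infty$, and uses the fundamental group of the monodromy manifold with its singular points removed.
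\end{abstract}

\maketitle

\section{Introduction}

\subsection{Transformations of Painlev\'e VI}
Once a class of special functions has been defined, one asks which identities hold among its members. For elliptic functions the answer consists of the addition theorem and the transformations attached to isogenies. For the Painlev\'e transcendents a short list of identities is known, and the problem is to show that it is complete. In this paper we do so for the sixth equation,
\begin{multline}\label{PVI}
 y''=\frac12\Big(\frac1y+\frac1{y-1}+\frac1{y-t}\Big)(y')^2
 -\Big(\frac1t+\frac1{t-1}+\frac1{y-t}\Big)y'\\
 +\frac{y(y-1)(y-t)}{2t^2(t-1)^2}
 \Big(\kappa_\infty^2-\frac{\kappa_0^2\,t}{y^2}+\frac{\kappa_1^2(t-1)}{(y-1)^2}
 +\frac{(1-\kappa_t^2)\,t(t-1)}{(y-t)^2}\Big).
\end{multline}
We denote it by $\PVI(\kappa)$, where $\kappa=(\kappa_0,\kappa_t,\kappa_1,\kappa_\infty)\in\CC^4$. A solution is called a \emph{transcendent} if $y$ and $y'$ are algebraically independent over $\CC(t)$, and \emph{classical} otherwise.

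The known identities are of three kinds. First there are the \emph{B\"acklund transformations} of Okamoto \cite{Ok}. Each is invertible, replaces $t$ by its image under a M\"obius map permuting $0,1,\infty$, and replaces $y$ by a rational function of $t,y,y'$. All six such M\"obius maps occur. On the parameters these transformations act as the group generated by the permutations and sign changes of the $\kappa_\nu$, together with
\begin{equation}\label{Okamoto}
 \kappa\mapsto\kappa+\rho\,(1,1,1,1),\qquad
 \rho=\tfrac12(1-\kappa_0-\kappa_t-\kappa_1-\kappa_\infty).
\end{equation}
This group contains the translations by all integer vectors with even sum.

Second there is the \emph{quadratic transformation}. It was found by Kitaev \cite{Ki}, and we use the equivalent form given in \cite{Ma,RGT,TOS}.

\begin{proposition}[\cite{Ma,RGT,TOS}]\label{quad}
Put
\begin{equation}
 t=\frac{(1+\sqrt{\hat t}\,)^2}{4\sqrt{\hat t}},\qquad
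 y=\frac{(\hat y+\sqrt{\hat t}\,)^2}{4\sqrt{\hat t}\,\hat y}.
\end{equation}
Then $\hat y(\hat t)$ is a transcendent of $\PVI(a,b,b,a)$ if and only if $y(t)$ is a transcendent of $\PVI(0,2b,0,2a)$. Each $y$ comes from exactly two transcendents, $\hat y$ and $\hat t/\hat y$.
\end{proposition}

Third, the solutions of $\PVI(0,0,0,0)$ were expressed by Picard through elliptic functions, and they inherit the addition theorem and isogenies of every degree. We say that $\kappa$ is of \emph{Picard type} if it is B\"acklund equivalent to $0$. This means that $\kappa$ is an integer vector with even sum, or that $\kappa\in(\ZZ+\frac12)^4$.

\subsection{Historical Overview}
The first question about (\ref{PVI}) concerns a single solution. Watanabe \cite{Wa} proved that every classical solution is algebraic or is governed by a Riccati equation. Cantat and Loray \cite{CL} gave a dynamical treatment of irreducibility, based on the action of analytic continuation on the monodromy data. The algebraic solutions were classified by Lisovyy and Tykhyy \cite{LT}.

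The next question concerns several solutions. Nishioka \cite{Ni} showed that distinct solutions of the first Painlev\'e equation, together with their derivatives, are algebraically independent. Nagloo and Pillay studied the other equations by model theory, assuming that the parameters are generic, that is, algebraically independent over $\QQ$. They proved that any dependence among solutions is already present in a pair \cite{NP2}, and for $\PVI$ that a solution depends on only finitely many others \cite{NP1}. Nagloo \cite{Na} then proved full independence for generic $\PVI$. Freitag and Nagloo \cite{FN} showed that relations between solutions of two generic equations of one family come from B\"acklund transformations. These theorems do not apply to rational parameters, which are common in applications. Nor can their conclusions hold for all $\kappa$, in view of Proposition \ref{quad}.

A parallel line of work looks for further transformations at special parameters. Tsuda, Okamoto and Sakai \cite{TOS} classified those that arise as quotients by a symmetry. Mazzocco and Vidunas \cite{MV} classified the quadratic polynomial maps of the monodromy manifold. They recovered the known quadratic and quartic transformations, and found a cubic transformation of Picard's solutions. As far as we know, it has remained open whether there are other algebraic transformations, and what the relations among transcendents are when $\kappa$ is arbitrary.

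We answer both questions. Take any finite family of transcendents, each with its own parameters not of Picard type, and with independent variables that are algebraic functions of one another. Theorem \ref{main} shows that the transcendents and their derivatives are algebraically independent, unless two of them are joined by a chain of B\"acklund transformations, quadratic transformations and their inverses. It also shows that adjoining transcendents of Picard type creates no relation involving the others.

Our starting point is the method of Forrester and Witte \cite{FW}. They identify the solution of $\PVI$ attached to a random matrix average by matching its behaviour at each of $t=0,1,\infty$ with the general expansion of Jimbo \cite{Ji}. This yields an exponent $\sigma$ and a coefficient $s$ at each point, and so the monodromy data. We make the same comparison between two transcendents known only to be algebraically related. The relation forces one exponent to be a linear function of the other, and one coefficient to be a monomial in the other. Jimbo's expansion holds only under restrictions on the parameters. We avoid them by using just one of its features: a circuit of the singularity multiplies $s$ by $e^{\pm2\pi i\sigma}$. This feature persists for all $\kappa$, and its dynamical use goes back to Goldman \cite{Go} and to \cite{CL}.

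The classical solutions in \cite{FW} lie at singular points of the monodromy manifold. These points play a part here too, since removing them may create a fundamental group, and this is the source of the quadratic transformation.

Section \ref{secIso} recalls the isomonodromy theory and sets up the local data. Section \ref{secPi} treats the fundamental group. The comparison at the fixed singularities is made in Section \ref{secComp}, and the classification is stated and proved in Section \ref{secMain}.

\section{Isomonodromy and Local Data at the Fixed Singularities}\label{secIso}

Equation (\ref{PVI}) governs the isomonodromic deformations of a $2\times2$ Fuchsian system with singularities $0,t,1,\infty$. Its monodromy matrices $M_\nu\in SL(2,\CC)$ have traces
\[
 p_\nu=2\cos\pi\kappa_\nu\quad(\nu=0,t,1),\qquad p_\infty=-2\cos\pi\kappa_\infty .
\]
A solution is labelled by
\[
 x_0={\rm tr}\,M_0M_t,\qquad x_1={\rm tr}\,M_tM_1,\qquad x_\infty={\rm tr}\,M_0M_1 .
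\]
These numbers lie on the monodromy manifold $S=S(\kappa)$, the irreducible cubic surface
\begin{equation}\label{cubic}
 x_0x_1x_\infty+x_0^2+x_1^2+x_\infty^2=A_0x_0+A_1x_1+A_\infty x_\infty+D,
\end{equation}
where
\begin{gather*}
 A_0=p_0p_t+p_1p_\infty,\qquad A_1=p_tp_1+p_0p_\infty,\qquad A_\infty=p_0p_1+p_tp_\infty,\\
 D=4-p_0^2-p_t^2-p_1^2-p_\infty^2-p_0p_tp_1p_\infty .
\end{gather*}
Let $V=V(\kappa)$ be the smooth part of $S$. Let $\iota_0$ be the involution $x_0\mapsto A_0-x_0-x_1x_\infty$ of $S$, which fixes the other two coordinates, and define $\iota_1,\iota_\infty$ similarly. By an \emph{even sign change} we mean the identity or the reversal of the signs of two coordinates. Put $\TT=\CC\setminus\{0,1\}$.

The following facts hold with no restriction on $\kappa$. Parts (i)--(iii) are in \cite{IIS2}. Part (iv) is in \cite{IIS1,IIS2}, the sign changes being supplied by Schlesinger transformations. See also \cite{CL}.

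\begin{proposition}[Inaba, Iwasaki and Saito]\label{RH}\mbox{}
\begin{enumerate}
\item[(i)] There is a smooth quasi-projective variety $\cM\to\TT$, with function field $\CC(t,y,y')$, on which (\ref{PVI}) defines a regular algebraic vector field lifting $d/dt$. Every path in $\TT$ lifts along its flow.
\item[(ii)] For $t_0\in\TT$ the monodromy map $\cM_{t_0}\to S$ is a proper holomorphic resolution of the finitely many singular points of $S$. The solutions lying over these points are Riccati solutions and fill a closed algebraic subset of $\cM$. If $\cM^\circ$ is its complement, then $\cM^\circ_{t_0}\to V$ is biholomorphic.
\item[(iii)] For a suitable choice of loops, independent of $\kappa$, continuation around $t=0,1,\infty$ acts on $V$ as $(\iota_1\iota_\infty)^{\pm1}$, $(\iota_\infty\iota_0)^{\pm1}$, $(\iota_0\iota_1)^{\pm1}$ respectively.
\item[(iv)] B\"acklund equivalent parameters give surfaces that differ by a permutation and an even sign change of the coordinates. If an even sign change $\epsilon$ maps $S(\kappa)$ onto $S(\tilde\kappa)$, then some B\"acklund transformation fixing $t$ sends the solution with data $x\in V(\kappa)$ to the solution with data $\epsilon x\in V(\tilde\kappa)$.
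\end{enumerate}
\end{proposition}

We identify $V$ with $\cM^\circ_{t_0}$. An \emph{algebraic} subset of $V$ will always mean one that is algebraic in $\cM^\circ_{t_0}$. For this structure the $x_\nu$ and the $\iota_\nu$ are merely holomorphic.

The branches of a solution at the fixed singularities are conveniently indexed by the Farey tessellation of the upper half plane $\HH$. Its vertices are the points of $\QQ\cup\{\infty\}$. For $\gamma=a/b$ and $\delta=c/d$ in lowest terms put $|\gamma\wedge\delta|=|ad-bc|$, so that $\gamma,\delta$ are adjacent when this number is $1$. Let $\iota_\nu$ act on $\HH$ as the reflection in the side of the triangle $(0,1,\infty)$ opposite to $\nu$. The three reflections generate a free product $G$ of three groups of order two, which also acts on $S$. Its even subgroup $\Gamma$ is $\pi_1(\TT)$, with $\HH/\Gamma=\TT$, and it acts on $V$ by analytic continuation.

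Each vertex $\gamma$ equals $g\nu$ with $g\in G$ and a unique $\nu\in\{0,1,\infty\}$, which we call its \emph{type}. We put $x_\gamma=x_\nu\circ g^{-1}$. This is well defined, since the stabiliser of $\nu$ fixes $x_\nu$. The stabiliser of $\gamma$ in $\Gamma$ is generated by the class $T_\gamma$ of a positive loop around $t=\nu$. If the triangles $(\delta_1,\delta_2,\delta)$ and $(\delta_1,\delta_2,\delta')$ share a side, the definition of the involutions gives
\begin{equation}\label{flip}
 x_\delta+x_{\delta'}={\rm const}-x_{\delta_1}x_{\delta_2}.
\end{equation}

\begin{lemma}\label{local}
For each vertex $\gamma$ there is a finite set $\Sigma\ni\pm2$ such that $x_\gamma:V\to\CC$ is a fibre bundle over $\CC\setminus\Sigma$ with fibre $\CC^*$. Writing $x_\gamma=2\cos\pi\sigma$ locally, there is a holomorphic fibre coordinate $u$ in which
\begin{equation}\label{twist}
 T_\gamma(\sigma,u)=(\sigma,e^{2\pi i\sigma}u).
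\end{equation}
On each such fibre $x_\delta$ is a Laurent polynomial in $u$ with extreme exponents $\pm|\gamma\wedge\delta|$. In particular, for $\delta\ne\gamma$ the functions $x_\gamma,x_\delta$ are local coordinates at a generic point of $V$.
\end{lemma}

\begin{proof}
By the action of $G$ and the symmetry of (\ref{cubic}), we may take $\gamma=0$. Write $x=x_0=\mu+\mu^{-1}$ with $\mu=e^{i\pi\sigma}$. For $x\ne\pm2$ the fibre is a conic with centre
\[
 (c_1,c_\infty)=\frac{(2A_1-xA_\infty,\ 2A_\infty-xA_1)}{4-x^2}.
\]
Put
\[
 u=(x_1-c_1)+\mu(x_\infty-c_\infty),\qquad v=(x_1-c_1)+\mu^{-1}(x_\infty-c_\infty).
\]
With $R(x)=x^2-A_0x-D$, equation (\ref{cubic}) becomes
\begin{equation}\label{uv}
 uv=\frac{\Delta(x)}{4-x^2},\qquad
 \Delta(x)=(x^2-4)R(x)+A_1^2+A_\infty^2-A_1A_\infty x .
\end{equation}
Let $\Sigma$ consist of $\pm2$ and the roots of $\Delta$. The involutions act by
\[
 \iota_1(u,v)=(-v,-u),\qquad \iota_\infty(u,v)=(-\mu^2v,-\mu^{-2}u).
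\]
This gives (\ref{twist}), after exchanging the names of $u$ and $v$ if necessary.

Both $x_1$ and $x_\infty$ contain $u$ and $u^{-1}$ with non-zero coefficients, and no higher powers. Applying $\iota_1,\iota_\infty$ shows the same for all neighbours of $\gamma$. Now relabel the vertices by an element of $PSL(2,\ZZ)$ so that $\gamma=1/0$. Then $|\gamma\wedge\delta|$ is the denominator of $\delta$. A vertex of denominator $d\ge2$ is the mediant of adjacent vertices $\delta_1,\delta_2$ with positive denominators $d_1+d_2=d$. The vertex $\delta'$ in (\ref{flip}) has denominator $|d_1-d_2|<d$. The claim follows from (\ref{flip}) by induction on $d$.
\end{proof}

Comparison of coefficients shows that the quartic in (\ref{uv}) factorises as
\begin{equation}\label{factor}
 \Delta(x)=(x^2-p_0p_tx+p_0^2+p_t^2-4)(x^2-p_1p_\infty x+p_1^2+p_\infty^2-4).
\end{equation}
Its roots are therefore
\begin{equation}\label{roots}
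 2\cos\pi(\kappa_0\pm\kappa_t),\qquad -2\cos\pi(\kappa_1\pm\kappa_\infty).
\end{equation}

\begin{remark}
Under Jimbo's hypotheses, the connection relation recalled in \cite{FW} shows that $u$ equals $s^{\pm1}$ times a function of $\sigma$. Thus (\ref{twist}) is the effect of $t\mapsto e^{2\pi i}t$ on the terms $s^{\pm1}t^{1\pm\sigma}$ in the expansion of the $\tau$-function.
\end{remark}

\section{Classical Solutions and the Quadratic Transformation}\label{secPi}

We now show that, outside the Picard family, any fundamental group of $V$ can be removed by undoing quadratic transformations.

\begin{proposition}\label{simply}
Suppose that $\Delta$ is not the square of a polynomial, and that neither $2$ nor $-2$ is a multiple root of $\Delta$. Then $V$ is simply connected.
\end{proposition}

\begin{proof}
Let $V^*$ be the part of $V$ over $\CC\setminus\Sigma$, for the map $x=x_0$. Then $\pi_1(V^*)$ maps onto $\pi_1(V)$. It is an extension of $\pi_1(\CC\setminus\Sigma)$ by the cyclic group generated by a circle $f$ in the fibre.

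No fibre of $x$ is a double line. For $x\ne\pm2$ this is clear. The fibre over $\pm2$ is
\[
 (x_1\pm x_\infty)^2-A_1x_1-A_\infty x_\infty+R(\pm2)=0 .
\]
It is a double line only if $A_\infty=\pm A_1$ and $A_1^2=4R(\pm2)$. By (\ref{uv}) these conditions say that $\Delta(\pm2)=\Delta'(\pm2)=0$, which is excluded.

Hence $x:V\to\CC$ has a local section over a disc about each point of $\Sigma$. So a loop around each such point has a lift that is contractible in $V$, and $\pi_1(V)$ is generated by $f$. A circuit of $x=2$ sends $\mu$ to $\mu^{-1}$. It exchanges $u$ and $v$, and so conjugates $f$ to $f^{-1}$. Therefore $f^2=1$ in $\pi_1(V)$.

Suppose that $\Delta$ has a root $x_*\ne\pm2$ of odd multiplicity $m$. Over a small disc about $x_*$ the sections $u=1$ and $v=1$ lie in $V$. By (\ref{uv}) their boundaries differ by $f^{\pm m}$. Thus $f^m=1$, and so $f=1$.

Otherwise, since $\Delta$ is a quartic and not a square, $2$ and $-2$ are both simple roots. As $\Delta(\pm2)=(A_1\mp A_\infty)^2$, we have $A_1=A_\infty=0$ and $R(2)\ne0$. The surface is then
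\[
 (2+x)(x_1+x_\infty)^2+(2-x)(x_1-x_\infty)^2=-4R(x).
\]
Put $\xi=x-2$. For small $\xi$, rescaling $x_1\pm x_\infty$ brings this to the smooth surface $w^2-1=\xi z^2$. In the fibre $\xi=-\varepsilon$, the class $f$ is represented by the real ellipse $w^2+\varepsilon z^2=1$. The rotations
\[
 (\xi,w,z)\mapsto(e^{-2i\phi}\xi,\,w,\,e^{i\phi}z),\qquad 0\le\phi\le\pi,
\]
deform the half $z\ge0$ of the ellipse into the half $z\le0$. Meanwhile the two endpoints traverse the boundaries of the discs $\{w=\pm1,\ z=0,\ |\xi|\le\varepsilon\}$. Hence $f=1$ in this case too.
\end{proof}

\begin{proposition}\label{unfold}
If $\kappa$ is not of Picard type, then $\PVI(\kappa)$ is obtained from an equation with simply connected $V$ by B\"acklund transformations and at most two quadratic transformations.
\end{proposition}

\begin{proof}
We may assume that the hypothesis of Proposition \ref{simply} fails. We claim that one of the following then holds.
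\begin{enumerate}
\item[(a)] Two of the $\kappa_\nu$ are integers.
\item[(b)] The $\kappa_\nu$ split into two pairs, each having an integer sum or difference, and these two integers $j,l$ have odd sum.
\end{enumerate}

Suppose that $\pm2$ is a multiple root. By (\ref{roots}), we get (a) if it is a double root of one factor in (\ref{factor}), and (b) if it is a root of both. Suppose that $\Delta$ is a square. Then either both factors are squares, which gives (a), or the two factors coincide. In the latter case $\{p_0,p_t\}=\pm\{p_1,p_\infty\}$. This gives (b), because of the minus sign in the definition of $p_\infty$.

In case (b), permute the parameters and change signs so that $\kappa_0-\kappa_t=j$ and $\kappa_1+\kappa_\infty=l$. Then $\rho\in-\kappa_t+\ZZ$, and (\ref{Okamoto}) leads to case (a). In case (a), a translation and a permutation bring $\kappa$ to the form $(0,2b,0,2a)$. This is the quadratic transform of $(a,b,b,a)$, for which (\ref{roots}) gives
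\[
 \Delta(x)=\big(x^2-4\cos^2\pi(a+b)\big)\big(x^2-4\cos^2\pi(a-b)\big).
\]
If $2a,2b\notin\ZZ$ the two factors are distinct, and Proposition \ref{simply} applies.

If $2a$ or $2b$ is an integer, then $\kappa$ is equivalent to $(0,0,0,c)$. Here $c\notin2\ZZ$, since $\kappa$ is not of Picard type. This is the quadratic transform of $(\frac c2,0,0,\frac c2)$. The latter is a permutation of $(0,\frac c2,0,\frac c2)$, which is the quadratic transform of $(\frac c4,\frac c4,\frac c4,\frac c4)$. Since $\frac c2\notin\ZZ$, the preceding case applies.
\end{proof}

\section{Comparison of Local Data}\label{secComp}

Let $\cC$ be a compact connected Riemann surface, and let $t_1,\dots,t_n$ be non-constant meromorphic functions on it. Let $\cC^\circ$ be the set on which no $t_i$ takes a value $0,1,\infty$, and fix $o\in\cC^\circ$. For $e\in\cC$ let ${\rm ord}_i(e)$ be the multiplicity of $t_i$ at $e$ if $t_i(e)\in\{0,1,\infty\}$, and $0$ otherwise.

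Take arbitrary parameters $\kappa^{(1)},\dots,\kappa^{(n)}$. Let $V_i$ be the smooth part of $S_i=S(\kappa^{(i)})$, identified with the fibre of $\cM^\circ_i$ over $t_i(o)$. Its trace functions are written $x_\gamma^{(i)}$. For a set $J$ of indices put $V_J=\prod_{i\in J}V_i$.

The group $\pi_1(\cC^\circ,o)$ acts on each $V_i$ through a subgroup of finite index in $\Gamma$. Let $\Lambda$ be any subgroup of finite index in $\pi_1(\cC^\circ,o)$. A \emph{cusp element} is a positive power, lying in $\Lambda$, of a positive loop around a point $e\in\cC\setminus\cC^\circ$, joined to $o$ by any path. It acts as
\begin{equation}\label{cusp}
 \lambda=(T_{\gamma_1}^{k_1},\dots,T_{\gamma_n}^{k_n}).
\end{equation}
Here $(k_1,\dots,k_n)$ is a positive multiple of $({\rm ord}_1(e),\dots,{\rm ord}_n(e))$, and $\gamma_i$ has type $t_i(e)$ whenever $k_i>0$.

For each $i$, every vertex occurs as $\gamma_i$, with $k_i>0$, in some cusp element. To see this, let $\Gamma_i$ be the image of $\pi_1(\cC^\circ,o)$ in $\Gamma$. Then $t_i$ factors through $\HH/\Gamma_i$, and $\cC$ maps onto the compactification of this curve. So every $\Gamma_i$-orbit of vertices is reached, and changing the path moves $\gamma_i$ through its orbit.

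Given $\lambda$, let $P_J\subset V_J$ be the set of points at which $x_{\gamma_i}^{(i)}=2\cos\pi\sigma_i\notin\Sigma$ with $\sigma_i\in\QQ$, for all $i\in J$ with $k_i>0$. By (\ref{twist}) its points are periodic under $\lambda$. It is a set of uniqueness in the following sense:
\begin{itemize}
\item[(U)] a holomorphic function on a connected open set meeting $P_J$ is zero if it vanishes on $P_J$.
\end{itemize}
Indeed the $\sigma_i$ are among the local coordinates, and their rational values accumulate. In particular $P_J$ lies in no proper analytic subset of $V_J$.

For one factor, the next result is the absence of invariant curves proved in \cite{Wa,CL}.

\begin{lemma}\label{nohyp}
No non-empty algebraic hypersurface of $V_J$ is invariant under $\Lambda$.
\end{lemma}

\begin{proof}
First let $C\subset V_i$ be an irreducible algebraic curve, invariant under $T_\gamma^k$ with $k\ge1$. We show that $x_\gamma$ is constant on $C$. Suppose that it is not. The normalisation of $C$ is a compact Riemann surface with finitely many punctures, so its bounded holomorphic functions are constant. The complement of $[-1,1]$ in the sphere is conformally a disc, so $x_\gamma(C)$ meets $[-1,1]$. Being open, $x_\gamma(C)$ contains a value $2\cos\pi\sigma\notin\Sigma$ with $\sigma$ real and irrational. By (\ref{twist}), the orbit of a point of $C$ over this value is dense in a circle of the fibre. Then $C$ contains the whole fibre, which contradicts its irreducibility.

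Now let $H\subset V_J$ be an invariant hypersurface, and argue by induction on $|J|$. After shrinking $\Lambda$ we may suppose $H$ irreducible. Choose $i\in J$ and put $J'=J\setminus\{i\}$. If $H$ does not dominate $V_{J'}$, then $H=H'\times V_i$ with $H'$ an invariant hypersurface, and the induction hypothesis applies.

Otherwise let $H_0$ be the set of smooth points of $H$ at which $H\to V_{J'}$ is a submersion. It is connected, its fibres are curves, and its image contains a Zariski open set. Take a cusp element with $\gamma_i=\nu\in\{0,1,\infty\}$ and $k_i>0$. Over a point of $P_{J'}$ in the image of $H_0$, each component of the fibre of $H$ is invariant under a power of $T_\nu$. By the first paragraph, the derivative of $x_\nu^{(i)}$ along the fibres of $H_0$ vanishes over $P_{J'}$. By (U) it vanishes identically.

This holds for all three values of $\nu$. But $x_0,x_1,x_\infty$ embed $V_i$ in $\CC^3$, so we have a contradiction.
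\end{proof}

\begin{lemma}\label{cover}
Let $i\notin J$, and let $Y\subset V_J\times V_i$ be an irreducible $\Lambda$-invariant algebraic subset that dominates $V_J$ and has the same dimension. Then there is an invariant algebraic set $E\subset V_J$, of codimension at least two, outside which $Y\to V_J$ is a finite unramified covering.
\end{lemma}

\begin{proof}
Let $E$ be the set of points having no neighbourhood over which $Y\to V_J$ is a finite unramified covering. It is invariant, because $\Lambda$ acts by biholomorphic maps.

Let $\bar Y$ be the closure of $Y$ in $V_J\times\bar V_i$, where $\bar V_i$ is a projective compactification. Let $Y_0\subset Y$ be the Zariski open set on which the projection is a local isomorphism. Then $E$ is the image of $\bar Y\setminus Y_0$ under a proper map, so it is a proper algebraic subset. Its components of codimension one would form an invariant hypersurface, and Lemma \ref{nohyp} excludes this.
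\end{proof}

We come to the comparison of exponents and coefficients. Let $C_r$ be the Chebyshev polynomial defined by $C_r(2\cos\phi)=2\cos r\phi$.

\begin{proposition}\label{compare}
Let $S,\tilde S$ be two monodromy manifolds, and let $F:V\to\tilde S$ be holomorphic. Suppose that
\[
 F\circ T_\gamma^k=T_\delta^l\circ F,\qquad k\ge0,\quad l\ge1,
\]
and that $\tilde x_\delta\circ F$ is not constant. Then $k\ge1$, and there are integers $r\ge1$ and $m$, with $|m|k=rl$, such that
\begin{equation}\label{cheb}
 \tilde x_\delta\circ F=\pm C_r(x_\gamma),\qquad \tilde u\circ F=g(\sigma)\,u^m .
\end{equation}
The second identity holds for $\sigma$ in some disc, in the coordinates of Lemma \ref{local}.
\end{proposition}

\begin{proof}
Put $X=\tilde x_\delta\circ F$. If $k=0$, every point of $F(V)$ is fixed by $T_\delta^l$. By (\ref{twist}) the function $X$ then takes only countably many values, so it is constant. Hence $k\ge1$.

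The function $X$ is invariant under $T_\gamma^k$. On a fibre with $\sigma$ real and irrational it is constant on a circle, and therefore constant. By the identity theorem $\partial X/\partial u=0$ everywhere. Thus $X=h(x_\gamma)$, with $h$ holomorphic and single valued on $\CC\setminus\Sigma$.

Restrict $\sigma$ to a small disc on which $h$ avoids $\tilde\Sigma$, and write $h=2\cos\pi\tilde\sigma(\sigma)$. Expand
\[
 \tilde u\circ F=\sum_{m\in\ZZ}g_m(\sigma)u^m .
\]
By (\ref{twist}), the commutation relation reads
\[
 g_m(\sigma)\big(e^{2\pi imk\sigma}-e^{2\pi il\tilde\sigma}\big)=0\qquad\text{for all }m .
\]
If $g_m\not\equiv0$, then $l\tilde\sigma-mk\sigma$ is constant. So exactly one $m$ occurs, and it is non-zero because $h$ is not constant. Consequently, for some constant $b$,
\[
 h(2\cos\pi\sigma)=2\cos\pi\Big(\frac{mk}{l}\,\sigma+b\Big).
\]
By continuation this holds for all $\sigma$ outside a discrete set. The left side is even in $\sigma$, so $b\in\ZZ$. It has period $2$, so $mk/l\in\ZZ$.
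\end{proof}

\begin{remark}
The last step uses the fact that $F$ is single valued. For Picard's equation the addition theorem produces relations such as $\sigma_3=\sigma_1+\sigma_2$, and $\cos\pi(\sigma_1+\sigma_2)$ is a two-valued function of $\cos\pi\sigma_1$ and $\cos\pi\sigma_2$. Simple connectivity is what will rule this out for other parameters.
\end{remark}

\section{Algebraic Relations among the Transcendents}\label{secMain}

Let $K$ be the field of meromorphic functions on $\cC$. Let $y_i$ be a transcendent of $\PVI(\kappa^{(i)})$ in the variable $t_i$, and put $y_i'=dy_i/dt_i$. We regard all of these as germs at $o$. For a set $J$ of indices let $d(J)$ be the transcendence degree over $K$ of the field generated by the $y_i,y_i'$ with $i\in J$. The subfamily indexed by $J$ is \emph{dependent} if $d(J)<2|J|$. A dependent family is \emph{minimal} if no proper subfamily is dependent.

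Two transcendents are \emph{related} if one is obtained from the other, together with its independent variable, by B\"acklund transformations, quadratic transformations and their inverses. Related transcendents generate fields with the same algebraic closure.

\begin{theorem}\label{main}
Let $y_1,\dots,y_n$ be a minimal dependent family of transcendents, and suppose that $\kappa^{(1)}$ is not of Picard type. Then $n=2$, the parameter $\kappa^{(2)}$ is not of Picard type, and $y_1,y_2$ are related. Apart from B\"acklund transformations, the chain joining them consists of at most two inverse quadratic transformations followed by at most two quadratic transformations.

Consequently, for any family in which no $\kappa^{(i)}$ is of Picard type,
\begin{equation}\label{trdeg}
 {\rm tr.deg}_K\,K(y_1,y_1',\dots,y_n,y_n')
 =2\times\#\{\text{classes of related transcendents}\}.
\end{equation}
\end{theorem}

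\begin{proof}
A single transcendent is not dependent, so $n\ge2$. By Proposition \ref{unfold} we may replace $y_1$ by a related transcendent for which $V_1$ is simply connected. This may require passing to a finite cover of $\cC$ and moving $o$ slightly, and it changes no $d(J)$.

\smallskip
\emph{Step 1: the invariant variety.}
Pull the spaces $\cM_i^\circ$ back to $\cC^\circ$ by the maps $t_i$, and form their fibre product. The $y_i$ define a germ of an integral curve in it. Let $Z$ be the Zariski closure of this germ. It is irreducible. Its ideal is stable under differentiation, so $Z$ is invariant under the flow.

By Proposition \ref{RH}(i), the fibre $Z_o\subset V_1\times\dots\times V_n$ is invariant under $\pi_1(\cC^\circ,o)$. Let $Y$ be an irreducible component of $Z_o$ containing the monodromy data of $(y_1,\dots,y_n)$. Let $\Lambda$ be its stabiliser, which has finite index.

Over a small disc about $o$ the flow trivialises the fibre product, factor by factor, and identifies $Z$ with the product of the disc and $Z_o$. Each projection of $Z$ attains its generic rank on a dense set. Hence
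\begin{equation}\label{rank}
 \text{the generic rank of }Y\to V_J\text{ is }d(J).
\end{equation}
By minimality $Y$ dominates every proper subproduct, and $\dim Y$ is $2n-2$ or $2n-1$. Lemma \ref{nohyp} excludes the second value.

\smallskip
\emph{Step 2: reduction to a pair.}
Put $W=V_2\times\dots\times V_{n-1}$, which is a point if $n=2$. By Lemma \ref{cover}, $Y\to V_1\times W$ is a finite covering outside an invariant set $E$ of codimension at least two. Let $Y^\circ$ be the part of $Y$ over the complement of $E$. It is a connected manifold.

For a ball $B\subset W$, the set $(V_1\times B)\setminus E$ is simply connected. Over it $Y^\circ$ splits into the graphs of finitely many holomorphic maps. By Hartogs' theorem these extend to holomorphic maps
\[
 F_1,\dots,F_q:V_1\times B\to S_n\subset\CC^3 .
\]
By (\ref{rank}), $Y\to W\times V_n$ has generic rank $\dim W+2$. So for some $\nu\in\{0,1,\infty\}$ the derivative of $x^{(n)}_\nu$ along $V_1$ does not vanish identically on $Y^\circ$. It then vanishes identically on no open subset.

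Take a cusp element (\ref{cusp}) with $\gamma_n=\nu$ and $k_n>0$. Let $P\subset W$ be the corresponding set of periodic points, and put $X=x_\nu^{(n)}\circ F_1$. By (U) we can choose $B$, centred at a point of $P$, so that for every $w\in B$ the slice $V_1\times\{w\}$ is not contained in $E$ and the function $X(\cdot,w)$ is not constant.

Let $w\in P\cap B$. A power of $\lambda$ fixes $w$. It preserves $Y$, so it permutes the maps $F_j(\cdot,w)$, and a further power fixes each of them. Proposition \ref{compare} now gives $k_1>0$ and
\[
 X(\cdot,w)=\pm C_r(x^{(1)}_{\gamma_1}).
\]
So far the sign and $r$ may depend on $w$. But at a point where $x^{(1)}_{\gamma_1}=3$ the possible values $\pm C_r(3)$ are distinct integers, and $X$ is continuous. After shrinking $B$, the sign and $r$ are therefore the same for all $w\in P\cap B$. By (U) and the irreducibility of $Y$,
\begin{equation}\label{rel}
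 x^{(n)}_\nu=\pm C_r(x^{(1)}_{\gamma_1})\qquad\text{on }Y .
\end{equation}

The image of $\Lambda$ in the $n$th copy of $\Gamma$ has finite index, so some element of $\Lambda$ moves $\nu$ to a vertex $\delta\ne\nu$. Applying it to (\ref{rel}) expresses $x^{(n)}_\delta$ on $Y$ as a function on $V_1$ as well. By Lemma \ref{local}, $x_\nu^{(n)}$ and $x_\delta^{(n)}$ are generically local coordinates on $V_n$, and $Y$ dominates $V_n$. Hence $Y\to V_1\times V_n$ has rank $2$. By (\ref{rank}) the pair $y_1,y_n$ is dependent, and minimality gives $n=2$.

\smallskip
\emph{Step 3: the second equation is not of Picard type.}
Now $E$ is finite and $V_1\setminus E$ is simply connected. So $Y^\circ$ is the graph of a single map $F:V_1\setminus E\to V_2$.

Suppose that $\kappa^{(2)}$ is of Picard type. Then $S_2$ is the surface (\ref{cubic}) with $A_0=A_1=A_\infty=0$ and $D=4$. The formula
\[
 (x_0,x_1,x_\infty)=-\big(\alpha+\alpha^{-1},\ \beta+\beta^{-1},\ \alpha\beta+(\alpha\beta)^{-1}\big)
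\]
defines an unramified double covering of $V_2$ by $(\CC^*)^2\setminus\{(\pm1,\pm1)\}$, and $F$ lifts to it. Thus $x^{(2)}_\nu\circ F=-(a+a^{-1})$, with $a$ holomorphic and single valued on $V_1\setminus E$.

By (\ref{rel}), locally $a=\pm\mu^{\pm r}$, where $x^{(1)}_{\gamma_1}=\mu+\mu^{-1}$. A small loop around $x^{(1)}_{\gamma_1}=2$ lifts to a loop in $V_1\setminus E$, because the fibres are connected. Along it $\mu$ is changed into $\mu^{-1}$. This contradicts the single-valuedness of $a$.

\smallskip
\emph{Step 4: the independent variables.}
We may now apply Proposition \ref{unfold} to $y_2$ too, and repeat Step 1 with both $V_1$ and $V_2$ simply connected. Outside finite sets, $Y$ is then a graph over each factor. It defines $\Lambda$-equivariant holomorphic maps $F:V_1\to S_2$ and $V_2\to S_1$, which are generically inverse to each other.

Take any cusp element $(T_\gamma^{k_1},T_\delta^{k_2})$. At least one of $k_1,k_2$ is positive. Apply Proposition \ref{compare} to one map and then to the other. This shows that both are positive, and that on $Y$ each of $x^{(1)}_\gamma$, $x^{(2)}_\delta$ is a polynomial in the other. Hence $r=1$. Also $|m|=1$, since $F$ is injective on a generic fibre, apart from finitely many points. The relation $|m|k_1=rk_2$ now gives $k_1=k_2$. We have proved that
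\begin{equation}\label{match}
 {\rm ord}_1(e)={\rm ord}_2(e)\quad\text{for all }e\in\cC,
 \qquad x^{(2)}_\delta=\pm x^{(1)}_\gamma\quad\text{on }Y .
\end{equation}

Every vertex occurs on either side, and distinct vertices have independent trace functions. So $\gamma\mapsto\delta$ is a well defined bijection $\varphi$ of the vertices, characterised by the second identity in (\ref{match}). On fibres $F$ has the form $u\mapsto gu^{\pm1}$, so it preserves the degrees of Laurent polynomials. By Lemma \ref{local},
\[
 |\varphi\gamma\wedge\varphi\gamma'|=|\gamma\wedge\gamma'| .
\]
Thus $\varphi$ is an automorphism of the Farey graph. The types give a proper colouring of this graph in three colours. Such a colouring is determined by its values on one triangle, so $\varphi$ permutes the types.

Let $\psi$ be the M\"obius map inducing this permutation of $0,1,\infty$. By (\ref{match}), the functions $t_2$ and $\psi(t_1)$ take each of these three values at the same points, with the same multiplicities. Hence
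\[
 \frac{t_2}{\psi(t_1)}\qquad\text{and}\qquad\frac{t_2-1}{\psi(t_1)-1}
\]
are constant. Since $t_1$ is not constant, both constants equal $1$, and $t_2=\psi(t_1)$.

\smallskip
\emph{Step 5: the monodromy data.}
Apply a B\"acklund transformation to $y_1$ so that $t_1=t_2$. By Proposition \ref{RH}(iv), $V_1$ remains simply connected. Repeat Step 4, using the same loops for both equations. Every cusp element now has $\gamma=\delta$, so on $Y$ we have
\begin{equation}\label{signs}
 (x_0^{(2)},x_1^{(2)},x_\infty^{(2)})
 =(\epsilon_0x_0^{(1)},\epsilon_1x_1^{(1)},\epsilon_\infty x_\infty^{(1)}),
 \qquad\epsilon_\nu=\pm1 .
\end{equation}
This sign change maps $S_1$ onto $S_2$. Comparing the cubic and quadratic terms in (\ref{cubic}) gives $\epsilon_0\epsilon_1\epsilon_\infty=1$. The set $Y$ contains the monodromy data of $(y_1,y_2)$. By Proposition \ref{RH}(iv), $y_2$ is a B\"acklund transform of $y_1$.

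Undoing the replacements of $y_1$ and $y_2$ gives the chain in the statement. For (\ref{trdeg}), choose one transcendent from each class. If these were dependent they would contain a minimal dependent subfamily, and hence a related pair.
\end{proof}

For a single equation the relations can be listed explicitly. Let $N(\kappa)$ be the order of the group of even sign changes preserving $S(\kappa)$. Thus $N=4$ if $A_0,A_1,A_\infty$ all vanish, $N=2$ if exactly two of them vanish, and $N=1$ otherwise. By Proposition \ref{RH}(iv), this group acts on the transcendents of $\PVI(\kappa)$ by B\"acklund transformations.

\begin{corollary}\label{same}
Let $\kappa$ not be of Picard type. Each orbit of this group consists of exactly $N(\kappa)$ transcendents. If $y_1(t),\dots,y_n(t)$ lie in distinct orbits, then $y_1,y_1',\dots,y_n,y_n'$ are algebraically independent over $\CC(t)$. In particular this holds for any distinct transcendents when at most one of $A_0,A_1,A_\infty$ vanishes.
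\end{corollary}

\begin{proof}
The graph of a transcendent is Zariski dense in $\cM$, so a birational map fixing it pointwise is the identity. Hence the orbits have $N(\kappa)$ elements.

Let $L(y)$ be the number of transcendents $\tilde y(t)$ of the same equation for which the pair $y,\tilde y$ is dependent, counting $y$ itself. By Theorem \ref{main} it suffices to show that $L(y)=N(\kappa)$. If $V$ is simply connected this follows from (\ref{signs}). Both numbers are unchanged by B\"acklund transformations. By Proposition \ref{unfold}, it remains to follow them through a quadratic transformation.

Proposition \ref{quad} gives $L(\hat y)=2L(y)$. Put $\alpha=2\cos2\pi a$ and $\beta=2\cos2\pi b$. Then
\[
 (A_0,A_1,A_\infty)=
 \begin{cases}
  (0,\ \beta-\alpha,\ 0), & \kappa=(a,b,b,a),\\
  (2\beta-2\alpha,\ 2\beta-2\alpha,\ 4-\alpha\beta), & \kappa=(0,2b,0,2a).
 \end{cases}
\]
The case $\alpha=\beta=\pm2$ is of Picard type and does not arise. In every other case $N(a,b,b,a)=2N(0,2b,0,2a)$, as required.
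\end{proof}

\begin{corollary}\label{transf}
Let $\kappa$ not be of Picard type, let $\tilde t$ be a non-constant algebraic function of $t$, and let $\Phi(t,y,y')$ be an algebraic function. Suppose that $\Phi$ carries one transcendent of $\PVI(\kappa)$ to a transcendent of some $\PVI(\tilde\kappa)$ in the variable $\tilde t$. Then $(\tilde t,\Phi)$ is a composition of B\"acklund transformations, quadratic transformations and their inverses.
\end{corollary}

\begin{proof}
The two transcendents form a minimal dependent family. By Theorem \ref{main}, $(\tilde t,\Phi)$ agrees with such a composition along the given solution. Since $t,y,y'$ are algebraically independent, the agreement is an identity of algebraic functions.
\end{proof}

\begin{remark}
The exclusion of the Picard family is necessary. The addition theorem gives minimal dependent triples of its transcendents, and isogenies give transformations of arbitrarily high degree. Relations lying wholly within that family belong to the theory of Manin kernels of elliptic curves, discussed in \cite{NP2}. Corollary \ref{transf} shows that the cubic transformation of \cite{MV} has no counterpart for any other parameters.
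\end{remark}

\begin{remark}
As an example with non-generic parameters, take the family $\kappa=(0,0,0,c)$, which arises from three-dimensional Frobenius manifolds. Here $A_0=A_1=A_\infty=4-4\cos\pi c$. So for $c\notin2\ZZ$ any distinct transcendents of this equation, together with their derivatives, are algebraically independent.
\end{remark}

\begin{remark}
In the terminology of \cite{NP2,NP1}, the conclusion $n=2$ is geometric triviality, and the finiteness of $N(\kappa)$ corresponds to $\omega$-categoricity. Our proof uses no model theory. It does depend on having the non-commuting circuits (\ref{twist}) at three fixed singularities, and it makes no claim about the other five Painlev\'e equations.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CL} S.~Cantat and F.~Loray, Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation, \emph{Ann. Inst. Fourier} \textbf{59} (2009), 2927--2978.

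\bibitem{FW} P.~J.~Forrester and N.~S.~Witte, Random matrix theory and the sixth Painlev\'e equation, \emph{J. Phys. A} \textbf{39} (2006), 12211--12233.

\bibitem{FN} J.~Freitag and J.~Nagloo, Algebraic relations between solutions of Painlev\'e equations, arXiv:1710.03304.

\bibitem{Go} W.~M.~Goldman, Ergodic theory on moduli spaces, \emph{Ann. of Math.} \textbf{146} (1997), 475--507.

\bibitem{IIS1} M.~Inaba, K.~Iwasaki and M.-H.~Saito, B\"acklund transformations of the sixth Painlev\'e equation in terms of Riemann--Hilbert correspondence, \emph{Int. Math. Res. Not.} (2004), no.~1, 1--30.

\bibitem{IIS2} M.~Inaba, K.~Iwasaki and M.-H.~Saito, Dynamics of the sixth Painlev\'e equation, in \emph{Th\'eories asymptotiques et \'equations de Painlev\'e}, S\'emin. Congr. \textbf{14}, Soc. Math. France, 2006, 103--167.

\bibitem{Ji} M.~Jimbo, Monodromy problem and the boundary condition for some Painlev\'e equations, \emph{Publ. Res. Inst. Math. Sci.} \textbf{18} (1982), 1137--1161.

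\bibitem{Ki} A.~V.~Kitaev, Quadratic transformations for the sixth Painlev\'e equation, \emph{Lett. Math. Phys.} \textbf{21} (1991), 105--111.

\bibitem{LT} O.~Lisovyy and Yu.~Tykhyy, Algebraic solutions of the sixth Painlev\'e equation, \emph{J. Geom. Phys.} \textbf{85} (2014), 124--163.

\bibitem{Ma} Yu.~I.~Manin, Sixth Painlev\'e equation, universal elliptic curve, and mirror of $\mathbf P^2$, \emph{Amer. Math. Soc. Transl. Ser. 2} \textbf{186} (1998), 131--151.

\bibitem{MV} M.~Mazzocco and R.~Vidunas, Cubic and quartic transformations of the sixth Painlev\'e equation in terms of Riemann--Hilbert correspondence, \emph{Stud. Appl. Math.} \textbf{130} (2013), 17--48.

\bibitem{Na} J.~Nagloo, Algebraic independence of generic Painlev\'e transcendents: $P_{III}$ and $P_{VI}$, \emph{Bull. Lond. Math. Soc.} \textbf{52} (2020), 100--108.

\bibitem{NP1} J.~Nagloo and A.~Pillay, On the algebraic independence of generic Painlev\'e transcendents, \emph{Compos. Math.} \textbf{150} (2014), 668--678.

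\bibitem{NP2} J.~Nagloo and A.~Pillay, On algebraic relations between solutions of a generic Painlev\'e equation, \emph{J. Reine Angew. Math.} \textbf{726} (2017), 1--27.

\bibitem{Ni} K.~Nishioka, Algebraic independence of Painlev\'e first transcendents, \emph{Funkcial. Ekvac.} \textbf{47} (2004), 351--360.

\bibitem{Ok} K.~Okamoto, Studies on the Painlev\'e equations I. Sixth Painlev\'e equation $P_{VI}$, \emph{Ann. Mat. Pura Appl.} \textbf{146} (1987), 337--381.

\bibitem{RGT} A.~Ramani, B.~Grammaticos and T.~Tamizhmani, Quadratic relations in continuous and discrete Painlev\'e equations, \emph{J. Phys. A} \textbf{33} (2000), 3033--3044.

\bibitem{TOS} T.~Tsuda, K.~Okamoto and H.~Sakai, Folding transformations of the Painlev\'e equations, \emph{Math. Ann.} \textbf{331} (2005), 713--738.

\bibitem{Wa} H.~Watanabe, Birational canonical transformations and classical solutions of the sixth Painlev\'e equation, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} \textbf{27} (1998), 379--425.

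\end{thebibliography}

\end{document}
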